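# Airy structures and intersection theory for arbitrary singular spectral curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the correlators of topological recursion are intersection numbers on moduli spaces of curves, whatever the singularities of the spectral curve. We use the recursion of Alexandrov, Bychkov, Dunin-Barkowski, Kazarian and Shadrin, which needs no admissibility condition. We rewrite it as an Airy structure and deduce that it is assembled from the basic curves $x=z^r$, $y=z^k$. For $r,k\ge2$ these are the cuspidal curves, whose correlators had no enumerative meaning so far. We construct a compact moduli space of $r$-th roots of meromorphic $k$-differentials, carrying a virtual class, and prove that its descendant integrals are these correlators. In particular, they generate a KP tau function.

## 1 Introduction

Topological recursion attaches multidifferentials $\omega_{g,n}$ to a curve equipped with two functions $x,y$ and a bidifferential. Many of its applications rest on two structural results. First, the recursion is equivalent to an Airy structure, that is, a system of differential constraints with a unique solution [KS, BBCCN]. Second, when $dx$ has simple zeroes at which $dy$ is regular and non-zero, the $\omega_{g,n}$ are integrals over $\overline{\mathcal M}_{g,n}$ [Eyn, DOSS].

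Borot, Kramer and Schüler [BKS] extended the first result to a class of singular curves, and the second to smooth curves with higher ramification. Their admissibility conditions exclude, among others, every curve on which $dx$ and $dy$ have a common zero. They asked whether a modified recursion could remove such conditions, and they expected intersection theory to represent the correlators.

A recursion valid for all curves has since been found in [ABDKS]. Let $r-1$ and $k-1$ be the orders of $dx$ and $dy$ at a ramification point. The basic curve of this *type* $(r,k)$ is known to compute the following classes.

| Type | Class | Reference |
|---|---|---|
| $k=1$ | Witten's $r$-spin class | [DNOPS] |
| $k=-1$ | negative $r$-spin class | [CGG] |
| $-r<k<0$ | top Chern class on the space of $r$-th roots of $\omega_{\log}^k$ | [BCGS] |

The types $k\ge2$ are missing, and they include every singular branch of an affine plane curve. Here an $r$-th root of $\omega_{\log}^k$ has sections, so there is no obstruction bundle as in [BCGS]. The $r$-th power of a section is not a $1$-form, so the construction of Witten's class does not apply either. On the algebraic side, the $\mathcal W(\mathfrak{gl}_r)$-constraints of [BCGS] determine the partition function only for special types; see also [BBD].

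The purpose of this article is to establish both structural results with no admissibility condition. In Part I we attach an explicit Airy structure to every spectral curve (Theorem 2.3). It reduces the recursion to the basic curves (Proposition 2.4).

Part II contains the main construction. We allow the $k$-differential to acquire poles, and regard it as a stable section of an orbifold $\mathbb P^1$-bundle. This gives proper moduli spaces with virtual classes. **Theorem 3.5** identifies their descendant integrals with the correlators of the basic curve. The proof shows that the theory in all degrees is a semisimple cohomological field theory, governed by the deformed curve $x=z^r+qz^{-k}$, and then lets $q$ tend to $0$.

In Part III we deduce the intersection formula for all spectral curves, **Theorem 6.1**. It applies for instance to
$$
x^p=y^q\quad(p,q\ge2),\qquad\qquad (y^2-x^3)^2=4x^5y+x^7 .
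$$
The second curve has type $(4,6)$ at the origin; we never assume that $r$ and $k$ are coprime.

Several ideas are borrowed. Maps twisted by $\omega_{\log}$ are the objects of the gauged linear sigma model [FJR, CJR], although we use no superpotential. The operator of Section 4.2 is a family version of Seidel's operator [Sei, Iri]. Deforming to a semisimple theory and passing to a limit is the strategy of [PPZ, CGG, BCGS].

**Remark 1.1.** The recursion of [ABDKS] agrees with that of Bouchard–Eynard for $k=\pm1$, but not for the other admissible types. We therefore make no claim on the $(r,s)$-classes conjectured in [BKS]. We also take the crosscap differential of [BKS] to be zero.

### Notation

We write $[n]=\{1,\dots,n\}$ and $(a)_d=a(a+1)\cdots(a+d-1)$. The symbol $\mathbf I\vdash[n]$ denotes a set partition. Cohomology has complex coefficients and is graded by complex degree. We always assume $n\ge1$ when we write $\omega_{g,n}$.

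# Part I – Airy structures

## 2 Airy structures without admissibility

### 2.1 Spectral curves and topological recursion

**Definition 2.1.** A *spectral curve* consists of a smooth curve $\Sigma$, meromorphic functions $x,y$, a fundamental bidifferential of the second kind $B$, and a finite set $\mathfrak a\subset\Sigma$ of *key points*. Near each $\alpha\in\mathfrak a$ we fix a coordinate $\zeta$ and require
$$
x=x(\alpha)+\zeta^{r},\qquad dy=-\lambda\zeta^{k-1}(1+O(\zeta))\,d\zeta,\qquad \lambda\neq0,\quad r\ge1,\quad s:=r+k>0 .
$$
We add an index $\alpha$ to $r,k,s,\lambda$ when needed. Note that $k\ne0$, since $y$ is meromorphic.

For a singular curve, one takes for $\Sigma$ its normalisation and for $\mathfrak a$ the zeroes of $dx$ with $s>0$. Zeroes with $s\le0$ do not contribute to the recursion.

Only $dy$ will matter, so we subtract $y(\alpha)$ locally when $k>0$. Then
$$
y=y_0(1+O(\zeta)),\qquad y_0:=-\lambda\zeta^k/k .
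$$
The *basic curve* of type $(r,k)$ is $\mathbb P^1$ with $x=\zeta^r$, $y=-\zeta^k/k$, $\mathfrak a=\{0\}$ and $B^{\rm std}=d\zeta_1d\zeta_2/(\zeta_1-\zeta_2)^2$.

We recall the recursion of [ABDKS, §2]. Put $\omega_{0,2}=B$ and
$$
\varsigma=\frac{\sinh(u\hbar^{1/2}\partial_x/2)}{u\hbar^{1/2}\partial_x/2},\qquad \nabla=u\,\varsigma\circ\frac1{dx}.
$$
For $I\subseteq[n]$ set
$$
\mathcal T_I=\sum_{g\ge0,\ j\ge1}\frac{\hbar^{g-1+j}}{j!}\,\nabla^{\otimes j}\omega_{g,j+|I|}(z,\dots,z,w_I).
$$
Here $\nabla$ acts on the first $j$ arguments before they are set equal to $z$. In $\mathcal T_\emptyset$, the terms $\omega_{0,1}$ and $\omega_{0,2}$ are replaced by
$$
\mathcal T^{\rm un}=u(\varsigma-1)y+\frac\hbar2\nabla^{\otimes2}\widetilde B,\qquad \widetilde B=B-\frac{dx_1dx_2}{(x_1-x_2)^2}.
$$
Define
$$
\sum_g\hbar^g\,\mathcal W_{g,n}=\frac{dx}{u}\,e^{\mathcal T_\emptyset}\sum_{\mathbf I\vdash[n]}\prod_{I\in\mathbf I}\mathcal T_I .
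$$
For $2g-1+n>0$ we have $[u^0]\mathcal W_{g,n}=\omega_{g,n+1}$, and the positive powers of $u$ involve only lower correlators. The recursion is
$$
\omega_{g,n+1}(z_0,w_{[n]})=\sum_{\alpha\in\mathfrak a}\operatorname*{Res}_{z=\alpha}\ \bar\omega_{g,n+1}(z,w_{[n]})\int_\alpha^zB(\cdot,z_0),
\qquad
\bar\omega_{g,n+1}=-\sum_{j\ge1}\Big(-d\,\frac1{dy}\Big)^j[u^j]\mathcal W_{g,n}. \tag{2.1}
$$

By [ABDKS, §2], the $\omega_{g,n}$ are symmetric. They are the Chekhov–Eynard–Orantin correlators when all key points have type $(2,1)$. Multiplying $y$ by $\lambda$ multiplies $\omega_{g,n}$ by $\lambda^{2-2g-n}$.

Define forms $d\xi^\alpha_{-p}$ by the expansion $B(z,w)=\sum_{p>0}p\,\zeta^{p-1}d\zeta\ d\xi^\alpha_{-p}(w)$ as $z\to\alpha$. By symmetry there is a finite decomposition
$$
\omega_{g,n}=\sum F_{g,n}\big[\begin{smallmatrix}\alpha_1&\cdots&\alpha_n\\p_1&\cdots&p_n\end{smallmatrix}\big]\prod_i d\xi^{\alpha_i}_{-p_i}(z_i).
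$$
The form $\omega_{g,n+1}-\bar\omega_{g,n+1}$ is holomorphic at each $\alpha$. After integration by parts, this gives the *loop equations*
$$
\sum_{j\ge0}\operatorname*{Res}_{z=\alpha}\ (\partial_y^jf)\,[u^j]\mathcal W_{g,n}=0,\qquad f\in\zeta\,\mathbb C[[\zeta]]. \tag{2.2}
$$
They hold trivially for $(g,n)=(0,0)$ and $(0,1)$.

### 2.2 From loop equations to PDEs

Introduce variables $t^\alpha_p$ for $\alpha\in\mathfrak a$ and $p>0$, and put $J^\alpha_p=\hbar\,\partial_{t_p^\alpha}$. Give $t^\alpha_p$ and $J_p^\alpha$ degree $1$, and $\hbar$ degree $2$. Let $\mathcal M$ be the space of series $\sum_{j\ge j_0}Z_j$, where $Z_j\in\mathbb C[\mathbf t,\hbar^{\pm1}]$ has degree $j$. The *partition function* is
$$
Z=e^F\in\mathcal M,\qquad F=\sum_{2g-2+n>0}\frac{\hbar^{g-1}}{n!}\sum F_{g,n}\big[\begin{smallmatrix}\boldsymbol\alpha\\\mathbf p\end{smallmatrix}\big]\prod_it_{p_i}^{\alpha_i}.
$$

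The *excess* of a normally ordered monomial in $\mathbf t,\mathbf J,\hbar$ is the sum of the lower indices of its $t$'s minus that of its $J$'s. Let $\widehat{\mathcal D}$ consist of the sums of such monomials whose excess is bounded above in each degree. It is an algebra, and it acts on $\mathcal M$.

Near $\alpha$, consider the currents and the field
$$
\mathcal J_+=\sum_p p\,t^\alpha_p\,\zeta^{p-1}d\zeta,\qquad
\mathcal J_-=\sum_{\alpha',p}d\xi^{\alpha'}_{-p}\,J^{\alpha'}_p,\qquad
\mathcal V=\frac{dx}{u}\,e^{\mathcal T^{\rm un}}e^{\nabla\mathcal J_+}e^{\nabla\mathcal J_-}.
$$

**Definition 2.2.** For $f\in\zeta\,\mathbb C[[\zeta]]$ we set
$$
H_{\alpha,f}=\sum_{j\ge0}\operatorname*{Res}_{z=\alpha}\,(\partial_y^jf)\,[u^j]\mathcal V,\qquad H_{\alpha,p}=H_{\alpha,\zeta^p}.
$$

**Theorem 2.3.** *For every spectral curve, the $H_{\alpha,p}$ form an Airy structure in $\widehat{\mathcal D}$. That is, $H_{\alpha,p}=J^\alpha_p+(\text{degree}\ge2)$, and each commutator $[H_{\alpha,p},H_{\alpha',p'}]$ has the form $\hbar\sum_{\alpha'',p''} P^{\alpha'',p''}H_{\alpha'',p''}$ with coefficients in $\widehat{\mathcal D}$. Up to a factor in $\mathbb C((\hbar))$, the partition function is the only element of $\mathcal M$ that they annihilate.*

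*Proof.* In degree at most $1$ we have $\mathcal V=dx/u+\mathcal J_++\mathcal J_-$. This gives the leading term $J^\alpha_p$.

Count orders at $\alpha$, giving $d\zeta$ order $1$ and $u$ order $-k$; the latter accounts for $\partial_y$. Then:

- $dx/u$ has order $s$, and $uy$ has order $0$;
- $u\partial_x$ has order $-s$, and $u^2\widetilde B/dx^2$ has order at least $-2s$;
- the coefficients of $t_l$ and $J_l$ in $u\mathcal J_\pm/dx$ have order at least $l-s$ and $-l-s$.

Hence the monomials of degree $j$ in $H_{\alpha,p}$ satisfy
$$
\text{excess}\le s(j-1)-p, \tag{2.3}
$$
with equality for the basic curve. In particular $H_{\alpha,p}\in\widehat{\mathcal D}$.

By Taylor's formula,
$$
e^{-F}\mathcal Ve^{F}\cdot1=\frac{dx}u\exp\Big(\mathcal T^{\rm un}+\nabla\mathcal J_++\sum_{j\ge1}\frac{(\nabla\mathcal J_-)^jF}{j!}\Big).
$$
Apply $\mathcal J_-(w_1)\cdots\mathcal J_-(w_n)$ and set $\mathbf t=0$. We have $\mathcal J_-(w)\mathcal J_+(z)=\hbar B(z,w)$, and $j$ currents $\mathcal J_-$ acting on $F$ give $\sum_g\hbar^{g-1+j}\omega_{g,j}$. The result is therefore $\sum_g\hbar^{g+n}\mathcal W_{g,n}$. As the forms $d\xi^\alpha_{-p}$ are linearly independent, (2.2) says exactly that $H_{\alpha,p}Z=0$.

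The lowest-degree term of any solution is killed by all the $J^\alpha_p$, so it is a multiple of a power of $\hbar$. Subtracting multiples of $Z$ degree by degree proves uniqueness.

Finally, let $P\in\widehat{\mathcal D}$ annihilate $Z$. Its lowest-degree part annihilates $1$, so it can be written $\sum P^{\alpha,p}J^\alpha_p$. The sum $\sum P^{\alpha,p}H_{\alpha,p}$ is defined in $\widehat{\mathcal D}$ by (2.3). Subtracting it from $P$ leaves an annihilator of $Z$ of higher degree, and we iterate. This applies to $P=\hbar^{-1}[H_{\alpha,p},H_{\alpha',p'}]$. ∎

For the basic curve, equality in (2.3) gives by induction the homogeneity property
$$
F_{g,n}[p_1,\dots,p_n]=0\quad\text{unless}\quad \textstyle\sum_ip_i=s(2g-2+n). \tag{2.4}
$$

### 2.3 Arbitrary dilaton shifts and changes of polarisation

Write
$$
(y-y_0)\,dx=\sum_{p>s_\alpha}y_{\alpha,p}\,\zeta^{p-1}d\zeta,\qquad
B-\delta_{\alpha,\alpha'}B^{\rm std}=\sum_{p,p'>0}\phi^{\alpha,\alpha'}_{p,p'}\,\zeta_1^{p-1}\zeta_2^{p'-1}d\zeta_1d\zeta_2
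$$
near $\alpha$ and near $(\alpha,\alpha')$ respectively. Let $F^0$ be the sum over $\alpha$ of the free energies of the basic curves of type $(r_\alpha,k_\alpha)$, with $y$ multiplied by $\lambda_\alpha$. Put
$$
F^1(\mathbf t)=F^0\big(t^\alpha_p+y_{\alpha,p}/p\big),\qquad
\hat\Phi=\exp\Big(\frac1{2\hbar}\sum\phi^{\alpha,\alpha'}_{p,p'}\frac{J^\alpha_pJ^{\alpha'}_{p'}}{pp'}\Big).
$$

**Proposition 2.4.** *The partition function is proportional to $\hat\Phi\,e^{F^1}$.*

*Proof.* Only indices $p>s_\alpha$ are shifted. By (2.4), each coefficient of $F^1$ is thus a polynomial in the $y_{\alpha,p}$, and $F^1$ has finitely many terms in each degree, all of positive degree. We may treat the $y_{\alpha,p}$ as formal variables.

First take $B=B^{\rm std}$ on a disjoint union of discs, and put $\Delta=y-y_0$. The shift replaces $\mathcal J_+$ by $\mathcal J_++\Delta\,dx$. It therefore turns $e^{-F^0}\mathcal V[y_0]e^{F^0}\cdot1$ into $e^{u\Delta}\,e^{-F^1}\mathcal V[y]e^{F^1}\cdot1$.

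Let $f_0=\zeta^p$, which is a constant times $y_0^{p/k}$, and let $f=\zeta^p(y/y_0)^{p/k}$. Taylor's formula gives $\sum_l\frac{\Delta^l}{l!}\partial_{y_0}^{j+l}f_0=\partial_y^jf$. Hence
$$
\sum_{j\ge0}(\partial_{y_0}^jf_0)\,[u^j]\big(e^{u\Delta}\mathcal V\big)=\sum_{j\ge0}(\partial_y^jf)\,[u^j]\mathcal V+dx\sum_{l\ge1}\frac{\Delta^l}{l!}\,\partial_{y_0}^{l-1}f_0 .
$$
The last term has order greater than $p+s>0$, so it has no residue. Thus $H_{\alpha,f}\,e^{F^1}=0$. Since $f=\zeta^p(1+O(\zeta))$, these equations for all $p$ imply $H_{\alpha,p}\,e^{F^1}=0$.

Now let $B$ be arbitrary. Conjugation by $\hat\Phi$ fixes the standard current $\mathcal J_-^{\rm std}$ and adds $\mathcal J_--\mathcal J_-^{\rm std}$ to $\mathcal J_+$. Restoring the normal order produces the factor $\exp\big(\frac\hbar2\nabla^{\otimes2}(B-B^{\rm std})\big)$. So $\hat\Phi\,\mathcal V[B^{\rm std}]\,\hat\Phi^{-1}=\mathcal V[B]$, and we conclude by uniqueness in Theorem 2.3. ∎

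# Part II – Moduli of meromorphic $k$-differentials

## 3 Constructing the moduli spaces

### 3.1 Stable sections

Fix a type $(r,k)$. Let $X$ be the orbifold obtained from $\mathbb P^1$ by taking an $r$-th root at $0$ and a $|k|$-th root at $\infty$. It carries an action of $\mathbb C^*$. A line bundle $N$ on a curve $C$ therefore defines an $X$-bundle $X_N\to C$.

A map $f:\mathcal C\to X_N$ lying over $\rho:\mathcal C\to C$ consists of line bundles $L_0,L_\infty$, an isomorphism
$$
L_0^{\,r}\cong L_\infty^{\,|k|}\otimes\rho^*N,
$$
and sections $\sigma_0,\sigma_\infty$ of $L_0,L_\infty$ with no common zero. The ratio $\sigma_0^r/\sigma_\infty^{|k|}$ is a meromorphic section of $\rho^*N$. The vertical tangent bundle pulls back to $L_0\otimes L_\infty$. The *degree* of $f$ is $\beta=|k|\deg L_\infty\in\mathbb Z$, and it can be negative.

**Definition 3.1.** A *decorated family* $\mathbf C$ is a projective family $C\to S$ of $n$-pointed prestable curves of genus $g$, over a smooth proper Deligne–Mumford stack, together with a line bundle $N$ on $C$. A *stable section* is an $n$-pointed twisted stable map $f:\mathcal C\to X_N$ whose projection $\rho$ is a *contraction*. This means that $\rho$ respects the markings and, on coarse curves, only contracts trees of rational curves to points. We write $\mathcal K_\beta(\mathbf C)$ for the stack of stable sections of degree $\beta$.

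**Lemma 3.2.** *The stack $\mathcal K_\beta(\mathbf C)$ is a proper Deligne–Mumford stack. It has a virtual class of dimension*
$$
\dim S+1-g+\frac{\beta+\deg N}{r}+\frac{\beta}{|k|}-\sum_i\operatorname{age}_i . \tag{3.1}
$$

*Proof.* Let $\mathfrak B(C)$ be the stack of contractions $(\mathcal C,\rho)$. If $C$ is stable, $\rho$ is the stabilisation map, so
$$
\mathfrak B(C)=S\times_{\overline{\mathcal M}_{g,n}}\mathfrak M^{\rm tw}_{g,n}.
$$
This is flat of relative dimension $0$ over $S$ [Beh, Ols]. In general, we stabilise $C$ étale locally by auxiliary markings which avoid the images of the contracted trees. This identifies $\mathfrak B(C)$ locally with an open substack of such a fibre product. So it is always flat of relative dimension $0$.

Twisted stable maps to $X_N/S$ of bounded degree form a proper stack [AV]. Respecting the markings is a closed condition, and being a contraction is open. It is also stable under specialisation. Indeed, a limit of contractions is an isomorphism over a dense open subset of $C$. Choose the auxiliary markings there; by separatedness of the moduli space of stable curves, the limit is then the stabilisation map.

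Over $\mathfrak B(C)$, our stack is open in the stack of sections of a smooth fibration. It thus has the relative perfect obstruction theory $(R\pi_*(L_0\otimes L_\infty))^\vee$. The virtual class is the virtual pull-back of $[\mathfrak B(C)]$, and (3.1) is Riemann–Roch. ∎

### 3.2 Basic properties

Let $V=H^*_{\rm CR}(X)$ with the orbifold Poincaré pairing $\eta$, and let $P$ be the class of a general point. Let $e_a$ ($0<a<r$) be the unit of the twisted sector of age $a/r$ at $0$. Let $e'_a$ ($0<a<|k|$) be the unit of the twisted sector of age $a/|k|$ at $\infty$. Put
$$
e_0=1,\qquad e_r=P/r=c_1(L_0),\qquad e'_{|k|}=P/|k|=c_1(L_\infty).
$$
Then $\eta(e_a,e_{r-a})=1/r$.

The $i$-th marking evaluates to the rigidified inertia stack of the restriction of $X_N$ to $p_i$. For classes $\gamma_i$ on these stacks, we define
$$
I_{\mathbf C}(\gamma_1,\dots,\gamma_n)=\sum_\beta\mathsf q^\beta\,\mathrm{pr}_*\Big([\mathcal K_\beta(\mathbf C)]^{\rm vir}\cap\prod_i\mathrm{ev}_i^*\gamma_i\Big)\in H^*(S)[\mathsf q^{\pm1}].
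$$
Let $\psi_i$ be the cotangent class of the coarse curve of $\mathcal C$. When $N$ is trivial and $C$ is stable, this is the Gromov–Witten theory of $X$. We denote its quantum product by $*$, and define operators $\mathsf S_0=\mathrm{id}$ and
$$
\eta(\mathsf S_j\gamma,\gamma')=\sum_{\beta>0}\mathsf q^\beta\langle\psi^{j-1}\gamma,\gamma'\rangle^X_{0,2,\beta}\qquad(j\ge1).
$$

**Lemma 3.3.** *The following properties hold.*

1. *$I_{\mathbf C}$ commutes with base change.*
2. *If $C$ is obtained by gluing two markings of a family $C^\nu$, then $I_{\mathbf C}$ is obtained from $I_{\mathbf C^\nu}$ by inserting the fibrewise diagonal, dual to $\eta$.*
3. *Let $\mathbf C$ be the universal curve over $\overline{\mathcal M}_{g,n}$ with a line bundle $N$. Let $\mathbf C'$ be the universal curve over $\overline{\mathcal M}_{g,n+1}$ with the pull-back of $N$, and let $\pi$ be the forgetful map. Then*
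$$
\pi_*I_{\mathbf C'}\big(\gamma_{[n]},c_1(L_\infty)\big)=\tfrac1{|k|}\,\mathsf q\partial_{\mathsf q}I_{\mathbf C}(\gamma_{[n]}).
$$
4. *Suppose that $C$ is stable and that $N$ is trivial along the markings. Let $\bar\psi_i$ be the cotangent class of $C$. Then inserting $\psi_i^d\gamma$ is the same as inserting $\sum_{j\le d}\bar\psi_i^{\,d-j}\,\mathsf S_j\gamma$.*

*Proof.* The arguments of [Beh] and [AGV, §§5, 8] do not use that the target is a product. We recall them.

(1) The stack $\mathfrak B(C)$ is flat over $S$, and virtual pull-backs commute with Gysin maps [Man].

(2) At the level of coarse curves, the gluing map $\mathfrak B(C^\nu)\to\mathfrak B(C)$ is finite and birational. Twisted nodes contribute the multiplicities which are built into $\eta$. These are identities of cycles, which can be checked locally, so the auxiliary markings reduce them to the stable case. A section over the glued curve is a section over the normalisation with matching evaluations. The normalisation sequence of $L_0\otimes L_\infty$ makes the obstruction theories compatible with the fibrewise diagonal.

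(3) The part of $\mathcal K_\beta(\mathbf C')$ where the last marking is untwisted is the universal curve over $\mathcal K_\beta(\mathbf C)$ [AV]. Its obstruction theory is pulled back, so its virtual class is the flat pull-back. The integral of $c_1(L_\infty)$ along the fibres is $\beta/|k|$.

(4) This is the argument of [KM]. The class $\psi_i-\bar\psi_i$ is the divisor $D_i$ on which the $i$-th marking lies on a contracted tail. Thus
$$
\psi_i^d=\bar\psi_i^d+\sum_{j=1}^dD_i\,\psi_i^{j-1}\bar\psi_i^{\,d-j}.
$$
On the tail, $\rho^*N$ is trivial. Splitting off the tail therefore gives the two-point invariants of $X$. ∎

### 3.3 The $(r,k)$ intersection numbers

Take the universal curve over $\overline{\mathcal M}_{g,n}$ with $N=\omega_{\log}^k$, and write $\overline{\mathcal H}_{g,n}^{\,r,k}(\beta)$ for the stack of stable sections. A smooth object is a curve with a meromorphic $k$-differential $\sigma_0^r/\sigma_\infty^{|k|}$ and roots of its divisors of zeroes and poles. The residue trivialises $N$ at the markings, so insertions lie in $V$.

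**Definition 3.4.** For $a_i\in[r]$ and $d_i\ge0$, we set
$$
\big\langle\psi^{d_1}e_{a_1},\dots,\psi^{d_n}e_{a_n}\big\rangle^{r,k}_{g,\beta}=\int_{[\overline{\mathcal H}^{\,r,k}_{g,n}(\beta)]^{\rm vir}}\prod_i\psi_i^{d_i}\,\mathrm{ev}_i^*e_{a_i}.
$$
We omit $\beta$ when it is zero.

In degree zero, the locus of smooth curves with $\sigma_\infty\not\equiv0$ parametrises $r$-th roots $L_0$ of $\omega_{\log}^k$ with a section. For $k>0$, the compactification adds curves on some components of which the differential is infinite.

**Theorem 3.5.** *For every type $(r,k)$ and $2g-2+n>0$, the correlators of the basic curve are*
$$
\omega_{g,n}=\sum_{a_i\in[r],\ d_i\ge0}\big\langle\psi^{d_1}e_{a_1},\dots,\psi^{d_n}e_{a_n}\big\rangle^{r,k}_{g}\ \prod_{i=1}^n\Big(\frac{a_i}r\Big)_{d_i}\frac{p_i\,d\zeta_i}{\zeta_i^{p_i+1}},\qquad p_i=rd_i+a_i. \tag{3.2}
$$

For $k<0$ this is a restatement of [BCGS], as we now check. The bundle $L_\infty$ has nonnegative degree on every component. If $\sigma_\infty$ has a zero, its total degree is positive. So in degree zero $\sigma_\infty$ vanishes nowhere, $\rho$ contracts nothing, and $L_0$ is an $r$-th root of $\omega_{\log}^k$. It has no sections, so the virtual class is the Euler class of $R^1\pi_*L_0$. Insertions of $e_r$ vanish, because $L_0^r$ is trivial at the markings. Formula (3.2) is then [BCGS, Theorem A], after rescaling $y$ by $1/k$.

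**Until the end of Part II we assume $k\ge1$.**

## 4 The cohomological field theory

Let $\Omega_{g,n}=I_{\mathbf C}$ for the universal curve with $N=\omega_{\log}^k$. The gluing maps pull $\omega_{\log}$ back to $\omega_{\log}$. The residues at the two branches of a node differ by a sign, which acts trivially on $V$. By Lemma 3.3(1) and (2), $\Omega$ is a cohomological field theory on $(V,\eta)$. We do not claim a flat unit.

We put
$$
q=\mathsf q^k,\qquad \deg\mathsf q=\frac1r+\frac1k,\qquad x(z)=z^r+qz^{-k}.
$$
By (3.1), for any decorated family,
$$
\deg I_{\mathbf C}(\gamma_{[n]})=\sum_i\deg\gamma_i+g-1-\frac{\deg N}{r}. \tag{4.1}
$$

### 4.1 The quantum cohomology of $X$

The following is well known; compare [MT].

**Lemma 4.1.** *For $\mathsf q\ne0$, we have $(V,*)\cong\mathbb C[z^{\pm1}]/(zx')$, with $e_a=z^a$ and $e'_a=(\mathsf q/z)^a$. Moreover,*
$$
\eta(\gamma,\gamma')=\sum_{x'(c)=0}\frac{\gamma(c)\gamma'(c)}{c^2x''(c)} .
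$$

*Proof.* For $0<a<r$, the product $e_a*e_1$ has degree at most $1$. A quantum correction of degree $\beta$ thus has $0<\beta<k$. Since $\deg L_\infty=\beta/k$, the third marking then has age $\beta/k$ at $\infty$. The correction would have total degree $1+\beta/r>1$, which is impossible. So $e_a*e_1=e_{a+1}$, and likewise at $\infty$.

By degree, $e_1*e_1'$ is a multiple of $\mathsf q$. The coefficient counts the identity map of $X$, so it is $1$. The relation $re_r=ke'_k$ is $zx'=0$, and both algebras have dimension $s$.

Both pairings are invariant. Both give $(z^a,1)=\delta_{a,r}/r$ for $-k<a\le r$; for the second one, take the residue of $z^{a-2}dz/x'$ at infinity. ∎

### 4.2 Shifting the twist

Let $p$ be the last marking on the universal curve $C$ over $S=\overline{\mathcal M}_{g,n+1}$. Put $N=\omega_{\log}^k$ and $N'=N(-kp)$.

**Lemma 4.2.** *There is a linear operator $\mathbb S$ such that*
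$$
I_{(C,N)}(\gamma_{[n]},\gamma)=I_{(C,N')}(\gamma_{[n]},\mathbb S\gamma),\qquad \mathbb S1=q^{-1}c_1(L_\infty).
$$

*Proof.* Blow up $C\times\mathbb P^1$ along $p\times\{0\}$, and let $\tilde p$ be the proper transform of $p\times\mathbb P^1$. With the line bundle $N'(k\tilde p)$, this is a decorated family over $S\times\mathbb P^1$.

Its fibre over $\infty$ is $(C,N)$. Its fibre over $0$ is $(C,N')$ glued to a two-pointed $\mathbb P^1$-bundle $Y$, on whose fibres the line bundle has degree $k$. The classes $1$, $e_a$, $e'_a$ and $c_1(L_0)$ are defined for any line bundle, so the insertions extend over $\mathbb P^1$.

By Lemma 3.3(1) the two fibres give the same class. By Lemma 3.3(2) we obtain the formula, where $\mathbb S\gamma$ is defined by pushing forward from the stable sections over $Y$ along evaluation at the node.

It remains to compute $\mathbb S1$. A stable section over $Y$ has degree $\beta=j-k$ with $j\ge0$. The value $j=0$ occurs only for the section at infinity. By (4.1), the coefficient of $\mathsf q^{j-k}$ in $\mathbb S1$ has degree $1-j/r-j/k$.

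Only one marking can be twisted, and it is twisted either at $0$ or at $\infty$. So at least one of $\deg L_0=j/r$ and $\deg L_\infty=j/k-1$ is an integer. If $j>0$, this forces the degree $1-j/r-j/k$ to be negative, and the coefficient vanishes.

For $j=0$, the moduli space is the $\mu_k$-gerbe of roots $L_\infty$ of the dual line bundle on $Y$. It is unobstructed, since the normal bundle has degree $-1$. Evaluation at the node identifies it with the divisor $\sigma_\infty=0$, whose class is $c_1(L_\infty)$. ∎

**Proposition 4.3.** *We have*
$$
\pi_*\Omega_{g,n+1}(\gamma_{[n]},1)=\partial_q\Omega_{g,n}(\gamma_{[n]}).
$$
*The product defined by $\Omega_{0,3}$ is $\gamma\circ\gamma'=z^{-k}\gamma\gamma'$. For $\mathsf q\neq0$ it is semisimple, with unit $\mathbf 1=z^k$.*

*Proof.* The bundle $N'$ is the pull-back of $\omega_{\log}^k$ from the universal curve over $\overline{\mathcal M}_{g,n}$. The first claim therefore follows from Lemma 4.2 and Lemma 3.3(3).

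On $\overline{\mathcal M}_{0,3}$ the bundle $N'$ is trivial. Hence $\Omega_{0,3}(\gamma_1,\gamma_2,\gamma_3)=\eta(\gamma_1*\gamma_2,\mathbb S\gamma_3)$. This is symmetric, so setting $\gamma_1=1$ gives $\mathbb S\gamma=\gamma*\mathbb S1$. Finally, $\mathbb S1=q^{-1}e'_k=z^{-k}$. ∎

### 4.3 Homogeneity

Define
$$
\mu=\deg-\tfrac12\in\operatorname{End}V,\qquad \delta=1-\frac{2k}r,\qquad E=\frac sr\,q\cdot1 .
$$
Combining (4.1) with Proposition 4.3 gives
$$
\deg\Omega_{g,n}(\gamma_{[n]})+\pi_*\Omega_{g,n+1}(\gamma_{[n]},E)=\Big((g-1)\delta+\sum_i\big(\mu_i+\tfrac\delta2\big)\Big)\Omega_{g,n}(\gamma_{[n]}).
$$
Here $\deg$ is the cohomological degree operator, and $\mu_i$ acts on the $i$-th argument. So for fixed $\mathsf q\ne0$, the theory $\Omega$ is homogeneous with Euler vector $E$.

We use Teleman's reconstruction theorem [Tel, §§7–8], in the form without flat unit [GZ, Theorem 1.8 and Remark 1.9] and with the conventions of [PPZ]. It states that a homogeneous semisimple theory equals $R.T.\Omega^{\rm top}$ for $n\ge1$, where $T=u(\mathbf 1-R^{-1}\mathsf v)$. Writing $\mathcal U=E\circ$, the series $R(u)=\mathrm{id}+O(u)$ and $\mathsf v(u)=\mathbf 1+O(u)$ satisfy
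$$
[R,\mathcal U]=u^2R'+u\mu R,\qquad u^2\mathsf v'+u\big(\mu+\tfrac\delta2\big)\mathsf v=\mathcal U(\mathbf 1-\mathsf v). \tag{4.2}
$$

In our case $\mathcal U$ is multiplication by $\frac srqz^{-k}\equiv x\pmod{zx'}$. It is invertible, so (4.2) determines $\mathsf v$.

The eigenvalues of $\mathcal U$ may repeat, but (4.2) still determines $R$. To see this, split matrices into blocks along the eigenspaces. The equation $[R_{j+1},\mathcal U]=(j+\mu)R_j$ determines the off-diagonal blocks of $R_{j+1}$. For $j=0$ it shows that the diagonal blocks of $\mu$ vanish. For $j\ge1$, its diagonal blocks then determine those of $R_j$.

## 5 Proof of Theorem 3.5

For $q\ne0$, let $\omega^q_{g,n}$ be the correlators of the curve
$$
\Sigma=\mathbb P^1,\qquad x=z^r+qz^{-k},\qquad y=-\frac{z^k}k,\qquad B=\frac{dz_1dz_2}{(z_1-z_2)^2}. \tag{5.1}
$$
Its key points are the $s$ zeroes $c$ of $x'$. All of them have type $(2,1)$.

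### 5.1 Laplace transform on the deformed curve

Choose coordinates with $x=x(c)+\theta_c^2/2$, and let $\sqrt{x''(c)}$ denote $d\theta_c/dz$ at $c$. For a form $\varphi$ near $c$, define the formal Gaussian integral
$$
\mathsf G_c[\varphi]=\frac1{\sqrt{2\pi u}}\int e^{-\theta_c^2/2u}\varphi .
$$
Let $\pi_c$ be the idempotents of $(V,*)$. By Lemma 4.1, the vectors $\epsilon_c=c\sqrt{x''(c)}\,\pi_c$ are orthonormal. Set
$$
\Xi(z)=\sum_c\frac{\epsilon_c}{\sqrt{x''(c)}\,(z-c)},\qquad
\check R^{-1}\gamma=\sum_c\mathsf G_c\big[\eta(\Xi,\gamma)\,dx\big]\epsilon_c,\qquad
\mathsf t=-\sum_c\mathsf G_c[dy]\,\epsilon_c .
$$
Let $\check\Omega^{\rm top}$ be the topological theory with unit $\mathsf t(0)$ and idempotents proportional to the $\epsilon_c$. Let
$$
\check\Omega=\check R.\check T.\check\Omega^{\rm top},\qquad \check T=u(\mathsf t(0)-\mathsf t).
$$
The theorem of [Eyn, DOSS] for compact curves with simple ramification states that
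$$
\omega^q_{g,n}=(-1)^n\,d_1\cdots d_n\int_{\overline{\mathcal M}_{g,n}}\check\Omega_{g,n}\Big(\bigotimes_{i=1}^n\ \sum_{l\ge0}\bar\psi_i^{\,l}(-\partial_{x_i})^l\,\Xi(z_i)\Big). \tag{5.2}
$$

**Proposition 5.1.** *We have $\check\Omega_{g,n}=\Omega_{g,n}$ for $n\ge1$.*

*Proof.* Let $\gamma$ be a Laurent polynomial with exponents in $[-k,r]$. The function $f_\gamma=\gamma/(zx')$ has poles only at the points $c$. Comparing residues gives
$$
\eta(\Xi,\gamma)=f_\gamma-f_\gamma(\infty). \tag{5.3}
$$
For any Laurent polynomial put $\mathsf K(\gamma)=\sum_c\mathsf G_c[\gamma\,dz/z]\,\epsilon_c$. Since $\mathsf G_c[dx]=0$, we have $\check R^{-1}\gamma=\mathsf K(\gamma)$ for exponents in $[-k,r]$. Also $\mathsf t=\mathsf K(z^k)$.

At $u=0$ we have $\mathsf K(\gamma)=\gamma$ in $V$. So $\mathsf t(0)=\mathbf 1$, and the two topological theories agree.

Differentiating under the integral and integrating by parts give
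$$
(u^2\partial_u+\mathcal U)\mathsf K(\gamma)=\mathsf K(x\gamma)-\tfrac u2\mathsf K(\gamma),\qquad \mathsf K(zx'\gamma)=u\,\mathsf K(z\gamma').
$$
We also have
$$
x=\tfrac sr\,qz^{-k}+\tfrac1r\,zx'=\tfrac sk\,z^r-\tfrac1k\,zx'.
$$
Therefore, for all $a\ge0$,
$$
\begin{aligned}
(u^2\partial_u+\mathcal U)\mathsf K(z^a)&=\tfrac sr\,q\,\mathsf K(z^{a-k})+u\big(\tfrac ar-\tfrac12\big)\mathsf K(z^a),\\
(u^2\partial_u+\mathcal U)\mathsf K(z^{-a})&=\tfrac sk\,\mathsf K(z^{r-a})+u\big(\tfrac ak-\tfrac12\big)\mathsf K(z^{-a}).
\end{aligned}
$$
Take $a\le r$ in the first line and $a<k$ in the second. We obtain
$$
(u^2\partial_u+\mathcal U)\check R^{-1}=\check R^{-1}(\mathcal U+u\mu),
$$
which is the first equation of (4.2). The first line with $a=k$ reads
$$
(u^2\partial_u+\mathcal U)\mathsf t=\check R^{-1}E-\tfrac{\delta}{2}\,u\,\mathsf t .
$$
Substituting $\mathsf t=\check R^{-1}\check{\mathsf v}$ gives the second equation of (4.2). By uniqueness, $\check R=R$ and $\check{\mathsf v}=\mathsf v$. ∎

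### 5.2 Descendants

Let $\zeta=x^{1/r}\sim z$ near $z=\infty$.

**Proposition 5.2.** *As all $z_i\to\infty$, the form $\omega_{g,n}^q$ has the expansion (3.2), with $\langle\cdots\rangle^{r,k}_g$ replaced by $\sum_\beta\mathsf q^\beta\langle\cdots\rangle^{r,k}_{g,\beta}$.*

*Proof.* Write $\Xi=\sum_{p>0}\Xi_p\zeta^{-p}$. Let $\gamma$ run over the basis $z^a$ ($0\le a\le r$) and $(\mathsf q/z)^a$ ($0<a<k$) of $V$. This basis does not depend on $\mathsf q$.

By (5.3), each $\Xi_p$ is a polynomial in $\mathsf q$. At $\mathsf q=0$ it equals $e_p$ if $p\le r$, and it vanishes otherwise.

The function $f_\gamma$ is the $x$-derivative of $z^a/a$, of $\log z$, or of $-(\mathsf q/z)^a/a$. At fixed $x$ we have
$$
\mathsf q\partial_{\mathsf q}\log z=-\frac{k(\mathsf q/z)^k}{zx'},\qquad \mathsf q\partial_{\mathsf q}\log(\mathsf q/z)=\frac{rz^r}{zx'} .
$$
Both $k(\mathsf q/z)^k$ and $rz^r$ represent $P$. Commuting the derivatives gives $\mathsf q\partial_{\mathsf q}f_\gamma=-\partial_xf_{P*\gamma}$, where the representative of $P*\gamma$ has exponents in $[-k,r]$. Hence $\mathsf q\partial_{\mathsf q}\Xi=-P*\partial_x\Xi$, that is,
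$$
\mathsf q\partial_{\mathsf q}\Xi_p=0\quad(p\le r),\qquad \mathsf q\partial_{\mathsf q}\Xi_{p+r}=\tfrac pr\,P*\Xi_p .
$$

For $a\in[r]$ we have $P\cup e_a=0$. The quantum differential equation of $X$ thus reads $\mathsf q\partial_{\mathsf q}\mathsf S_{j+1}e_a=P*\mathsf S_je_a$. Moreover $\mathsf S_{j+1}$ vanishes at $\mathsf q=0$. By induction,
$$
\Xi_{rj+a}=(a/r)_j\,\mathsf S_je_a .
$$
Since $(-\partial_x)^l\zeta^{-p}=(p/r)_l\,\zeta^{-p-rl}$, it follows that
$$
\sum_l\bar\psi^{\,l}(-\partial_x)^l\,\Xi=\sum_{a,d}\Big(\frac ar\Big)_d\,\zeta^{-rd-a}\sum_{j\le d}\bar\psi^{\,d-j}\,\mathsf S_je_a .
$$
Insert this in (5.2), and apply Proposition 5.1 and Lemma 3.3(4). ∎

### 5.3 The singular limit

The next lemma is an instance of the compatibility with limits found in [ABDKS]. We include a proof.

**Lemma 5.3.** *For each $\varrho>0$, the form $\omega^q_{g,n}$ extends holomorphically to the domain $|z_i|>\varrho$, $k|q|<r\varrho^s$. At $q=0$ it is the correlator of the basic curve.*

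*Proof.* We first show that for $q\ne0$, the form $\bar\omega_{g,n+1}$ of (2.1) is holomorphic at $z=0$. Count orders there as in Theorem 2.3, with $u$ of order $-k$. Now $x$ has order $-k$, so $dx/u$, $uy$ and $u\partial_x$ have order $0$. The correlators are holomorphic at $0$, and the terms involving $\widetilde B$ have nonnegative order. So $\bar\omega_{g,n+1}$ has at most a simple pole. It is exact, so it has none.

For $k|q|<r\varrho^s$, all key points lie in $|z|<\varrho$. The sum of residues in (2.1) is therefore an integral over a circle $|z|=\varrho'$ with $\varrho<\varrho'<|z_0|,|w_i|$.

On this circle, the integrand is a differential polynomial in lower correlators, $B$, $x'$, $y'$, $1/x'$ and $1/y'$. By induction it is holomorphic in $q$. At $q=0$, the integral is the recursion for the basic curve. ∎

*Proof of Theorem 3.5.* The local coordinate $1/\zeta$ at infinity depends holomorphically on $q$ and equals $1/z$ at $q=0$. By Lemma 5.3, the Laurent polynomials $\sum_\beta\mathsf q^\beta\langle\cdots\rangle^{r,k}_{g,\beta}$ of Proposition 5.2 are regular at $\mathsf q=0$. Their constant terms are the coefficients of the correlators of the basic curve. This is (3.2). ∎

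The same argument shows that $\langle\psi^{d_1}e_{a_1},\dots,\psi^{d_n}e_{a_n}\rangle^{r,k}_{g,\beta}=0$ for $\beta<0$ and $n\geq 1$, although the moduli spaces need not be empty.

# Part III – Applications to intersection theory

## 6 Representation of correlators via intersection theory

### 6.1 Arbitrary spectral curves

At a key point $\alpha$ of type $(r,k)$, define a Laplace map on holomorphic forms by
$$
\mathfrak L_\alpha\big[\zeta^{rd+a-1}d\zeta\big]=\Big(\frac ar\Big)_d\,\psi^de_a,\qquad a\in[r],\quad d\ge0 .
$$
Put $\mathsf T_\alpha=\mathfrak L_\alpha[(y-y_0)\,dx]$, and define the vertex amplitudes
$$
\langle\!\langle\gamma_1,\dots,\gamma_l\rangle\!\rangle^\alpha_h=\sum_{m\ge0}\frac{\lambda_\alpha^{2-2h-l-m}}{m!}\,\big\langle\gamma_1,\dots,\gamma_l,\underbrace{\mathsf T_\alpha,\dots,\mathsf T_\alpha}_{m}\big\rangle^{r_\alpha,k_\alpha}_h .
$$
The sum is finite by (2.4).

**Theorem 6.1.** *For every spectral curve and $2g-2+n>0$,*
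$$
\omega_{g,n}(z_1,\dots,z_n)=\sum_{\Gamma}\frac1{|\operatorname{Aut}\Gamma|}\sum_{\alpha:\,\mathrm{Vert}(\Gamma)\to\mathfrak a}\ \prod_{v\in\mathrm{Vert}(\Gamma)}\langle\!\langle\ \cdots\ \rangle\!\rangle^{\alpha(v)}_{h(v)} .
$$
*The sum runs over stable graphs of genus $g$ with $n$ legs, and $h(v)$ is the genus of $v$. The insertions are as follows.*

- *The $i$-th leg, attached to a vertex labelled $\alpha$, carries $\mathfrak L_\alpha[B(\cdot,z_i)]$.*
- *An edge between vertices labelled $\alpha$ and $\alpha'$ carries $(\mathfrak L_\alpha\otimes\mathfrak L_{\alpha'})\big[B-\delta_{\alpha,\alpha'}B^{\rm std}\big]$.*

*Proof.* By Theorem 3.5, the free energy of a basic curve is
$$
\sum_{h,l}\frac{\hbar^{h-1}}{l!}\big\langle\mathfrak L[\mathcal J_+],\dots,\mathfrak L[\mathcal J_+]\big\rangle^{r,k}_h .
$$
Rescale by $\lambda_\alpha$ and shift $\mathcal J_+$ by $(y-y_0)\,dx$. This shows that $F^1$ in Proposition 2.4 generates the amplitudes $\langle\!\langle\cdots\rangle\!\rangle^\alpha_h$.

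By Wick's theorem, $\log(\hat\Phi\,e^{F^1})$ is the sum over connected stable graphs with the stated edge weights. Passing from $F_{g,n}$ to $\omega_{g,n}$ replaces $t_p^\alpha$ by $d\xi^\alpha_{-p}(z_i)$. This turns $\mathcal J_+$ into $B(\cdot,z_i)$. ∎

### 6.2 Integrability

By [ABDKS, §6], the recursion (2.1) on a rational curve is KP integrable. Theorem 3.5 thus gives an analogue of the Witten–Kontsevich theorem for $k$-differentials.

**Corollary 6.2.** *For all $r,k\ge1$, the series*
$$
\exp\Bigg(\sum_{\substack{g\ge0,\ n\ge1\\2g-2+n>0}}\frac1{n!}\sum_{a_i,d_i}\big\langle\psi^{d_1}e_{a_1},\dots,\psi^{d_n}e_{a_n}\big\rangle^{r,k}_g\prod_i\Big(\frac{a_i}r\Big)_{d_i}p_i\,t_{p_i}\Bigg)
$$
*is a KP tau function. At $\hbar=1$, it is the partition function of the explicit Airy structure of Theorem 2.3.*

### 6.3 The ordinary cusp in genus one

We compare both sides of (3.2) in the first new case. For the basic curve, (2.1) gives
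$$
\omega_{1,1}=d\Big(\frac{\widetilde B(\zeta,\zeta)}{2\,dx\,dy}-\frac1{24}\partial_y^2\partial_xy\Big)=\frac{s(rk-1)}{24r}\,\frac{d\zeta}{\zeta^{s+1}} .
$$
For $(r,k)=(2,3)$, Theorem 3.5 then predicts $\langle\psi^2e_1\rangle^{2,3}_1=\frac5{36}$.

On the geometric side, $\mathsf S_1e_1=3qz^{-2}$ and $\mathsf S_2e_1=2q\cdot1$. Lemma 3.3(4) gives
$$
\langle\psi^2e_1\rangle_1^{2,3}=\int_{\overline{\mathcal M}_{1,1}}\bar\psi\,\Omega_{1,1}(3qz^{-2})+2q\int_{\overline{\mathcal M}_{1,1}}\Omega_{1,1}(1).
$$
The first term is $\frac1{24}$ times the trace of $\circ$-multiplication by $3qz^{-2}$, which gives $\frac{10}{24}$.

The second term comes from degree $\beta=-3$, where the differential is infinite on the whole curve. The moduli space parametrises cube roots $L_\infty$ of $\omega_{\log}^{-3}$, with obstruction bundle $R^1\pi_*L_\infty$. By Chiodo's formula [Chi], this line bundle has degree $-\frac1{24}\big(3+\frac13\big)=-\frac5{36}$.

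The total is $\frac{10}{24}-\frac{10}{36}=\frac5{36}$, as predicted.
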